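\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\renewcommand{\epsilon}{\varepsilon}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Calogero--Moser models beyond integrability]{Blowup threshold and generic regularity for Calogero--Moser models beyond integrability}
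\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing continuum Calogero--Moser equation with a smooth external potential and a smooth Hartree interaction of arbitrary size. This class contains the focusing intermediate nonlinear Schr\"odinger equation at every finite depth. For every equation in the class, we prove that $2\pi$ is the exact mass threshold for finite-time blowup of smooth solutions, that blowup can occur on any prescribed finite set, and that the generic smooth solution is global, with no restriction on its mass. At finite depth we also find global Schwartz solutions, with mass arbitrarily close to $2\pi$, whose Sobolev norms grow exponentially. The main tool is a reformulation of the equation as Newton's equation for a self-adjoint operator, whose solution remains regular through blowup.
\end{abstract}

\maketitle

\section{Introduction}

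We study complex-valued solutions on the line of
\begin{equation}\tag{CCM$_W$}\label{eq}
iu_t+u_{xx}-2iu\Pi^+\partial_x(|u|^2)=Wu,\qquad W=V+K*|u|^2,
\end{equation}
where $\Pi^+$ is the projection onto positive frequencies. Throughout, $V$ and $K$ are real, $K$ is even, and
\begin{equation}\label{admissible}
V(x)=\int e^{isx}\,d\alpha_V(s),\qquad K(x)=\int e^{isx}\,d\alpha_K(s)
\end{equation}
for complex measures whose total variations have finite moments of all orders. Schwartz functions and smooth periodic functions are allowed, and nothing is assumed to be small. The initial data belong to $H^\infty(\R)$. The flow conserves the mass $M(u)=\int|u|^2$, and we write $(T_-,T_+)$ for the maximal lifespan.

Two members of this class are completely integrable. The case $V=K=0$ is the focusing \emph{continuum Calogero--Moser model} (CCM), derived in \cite{ABW}. The other is the focusing \emph{intermediate nonlinear Schr\"odinger equation} of depth $0<h<\infty$,
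\begin{equation}\tag{INLS}\label{inls}
iu_t+u_{xx}-iu(1+i\mathcal T_h)\partial_x(|u|^2)=0,
\end{equation}
where $\mathcal T_h$ has symbol $-i\coth(h\xi)$. Its defocusing counterpart was introduced to describe packets of internal waves \cite{Pel,PG}, and CCM is its infinite-depth limit. It is the case of \eqref{eq} in which
\[
V=0\qtq{and}K(x)=-\frac1\pi\int\frac{|s|\,e^{isx}}{e^{2h|s|}-1}\,ds .
\]
For general $V$ and $K$, we know of no conserved quantity other than mass and energy.

CCM is usually posed on the Hardy space $\Pi^+L^2$, where its behavior changes at the mass $2\pi$ of the soliton $\sqrt2/(x+i)$. G\'erard and Lenzmann \cite{GL} proved that smooth solutions of mass at most $2\pi$ are global, and that their Sobolev norms are bounded when the mass is less than $2\pi$. Hogan and Kowalski \cite{HK} showed that this is sharp: just above $2\pi$ there are solutions whose Sobolev norms tend to infinity, in finite or infinite time. Kim, Kim, and Kwon \cite{KKK} then constructed smooth solutions that blow up in finite time.

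These results rely on structures that a nonzero $W$ destroys: the Hardy space, the explicit formula of \cite{KLV}, and the conserved quantities of CCM. It is therefore natural to ask whether the threshold is an artifact of integrability or of infinite depth, and whether blowup is the rule or the exception above it. Our main theorem answers both questions.

\begin{theorem}[Threshold and generic regularity]\label{main}
The following hold for every equation \eqref{eq}.
\begin{enumerate}
\item[(a)] If $u_0\in H^\infty$ and $M(u_0)\le2\pi$, then the solution is global. If $M(u_0)<2\pi$, it is bounded in $H^1$.
\item[(b)] For every $M>2\pi$ there is $u_0\in H^\infty$ with $M(u_0)=M$ such that $T_+<\infty$ and $\lim_{t\nearrow T_+}\|u(t)\|_{H^s}=\infty$ for all $s>0$.
\item[(c)] The data whose solutions are global in both time directions form a dense $G_\delta$ subset of $H^\infty$.
\end{enumerate}
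\end{theorem}

Part (b) follows from a description of all singularities, which is complete up to a nondegeneracy condition.

\begin{theorem}[Blowup profiles]\label{profiles}
If a solution of \eqref{eq} has $T_+<\infty$, then there are $N\ge1$ distinct points $x_j$ and a nonzero $w\in H^\infty$ vanishing at each $x_j$ such that
\begin{equation}\label{limit}
|u(t,x)|^2\,dx\rightharpoonup|w(x)|^2\,dx+2\pi\sum_{j=1}^N\delta_{x_j}\qtq{as}t\nearrow T_+ .
\end{equation}
Conversely, let $x_1,\dots,x_N$ be distinct points, $N\geq 1$, and let $w\in H^\infty$ satisfy $w(x_j)=0$ and $w'(x_j)\ne0$ for all $j$. Then \eqref{limit} holds for some $H^\infty$ solution with $T_+<\infty$.
\end{theorem}

Here $\rightharpoonup$ denotes convergence against bounded continuous functions.

At finite depth, $2\pi$ is also the threshold for growth of global solutions. The growth is much faster than the lower bound $|t|^s$ of \cite{HK} and the rate $|t|^{2s}$ of the CCM multisolitons \cite{GL}.

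\begin{theorem}[Exponential turbulence]\label{exponential}
Let $0<h<\infty$, $2\pi<M<4\pi$, and $a>0$. There is a global solution of \eqref{inls} of mass $M$, Schwartz at each time, such that for every $s\ge0$,
\[
\|u(t)\|_{H^s}\sim_s e^{as|t|}\qquad\text{uniformly for }t\in\R .
\]
\end{theorem}

We now describe the earlier work more fully. De Moura and Pilod \cite{dMP} proved local well-posedness of \eqref{inls} in $H^s$ for $s>\frac12$. Chapouto, Forlano, and Laurens \cite{CFL} reached all $s>0$ and proved global well-posedness for small mass; Hadama \cite{Had} treated small data in $L^2$. We are not aware of an earlier construction of blowup for \eqref{inls}, or of a global existence theorem for a dense set of large data. Combining Theorem~\ref{main} with \cite{CFL} gives the following.

\begin{corollary}\label{rough}
For all $s>0$ and $0<h<\infty$, the data for which the solution of \eqref{inls} is global form a dense $G_\delta$ subset of $H^s(\R)$.
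\end{corollary}

For CCM itself, Killip, Laurens, and Vi\c{s}an \cite{KLV} proved global well-posedness in the Hardy space below mass $2\pi$. Kim and Kwon \cite{KK} proved soliton resolution, which includes the quantization of the concentrating mass; see also \cite{TZ}. Blowup rates are studied in \cite{JK,JKKK}. The closest precedent for our blowup criterion is the work of Chen and Lenzmann \cite{CL} on the integrable equation on the torus. For finite-gap data in the Hardy space, they show that blowup occurs when an eigenvalue of a matrix reaches the unit circle. They deduce the analogue of \eqref{limit}, with rates, and give multi-bubble examples that are unstable.

We do not determine blowup rates, and we prove infinite-time growth only for \eqref{inls}. Genericity is understood in the full space $H^\infty$, since the Hardy space is not invariant under \eqref{eq}.

\subsection{Overview of proof}
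The Calogero--Moser particles are the eigenvalues of a freely moving Hermitian matrix \cite{OP,KKS}, and an external potential acts on that matrix through Newton's equation; see \cite{Pol}. We prove a continuum version of this fact. Let $\cL_u=-i\partial_x-u\Pi^+\overline u$ be the Lax operator of CCM. Theorem~\ref{newton} shows that $|u(t)|^2dx$ is the spectral measure, associated with $u_0$, of the operator $X(t)$ that solves
\[
\ddot X=-2W'(X),\qquad X(0)=x,\qquad \dot X(0)=2\cL_{u_0}.
\]
The force is bounded and Lipschitz, so $X(t)$ exists for all time. The operator $L=\frac12\dot X$ is no longer isospectral. What survives is the identity
\[
[X,L]=i\big(1-\tfrac1{2\pi}\proj{u_0}\big).
\]

In Section~\ref{s:structure} we classify the solutions of this commutation relation, starting from a differential inequality in the spirit of Mourre \cite{Mou}. Each consists of a smooth field and finitely many point masses $2\pi$. It follows that the solution blows up exactly when $X(t)$ first has an eigenvalue.

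Such an eigenvalue is embedded in the continuous spectrum. As in the Fermi golden rule (see, for example, \cite{AHS}), it can persist under a perturbation only if a certain complex number vanishes. In Section~\ref{s:perturb} we use this twice. First, under a nondegeneracy condition, the flow dissolves the point masses immediately; running this backwards produces blowup. Second, the vanishing of a complex number is two real conditions, while time supplies only one parameter. Hence almost every trajectory in a suitable family has no eigenvalue, and Baire's theorem gives generic global existence.

Theorem~\ref{exponential} is proved separately in Section~\ref{s:growth}, by an explicit formula.

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. We set $D=-i\partial_x$ and $\Pi=\Pi^+$. Inner products are antilinear in the first argument, $\|\cdot\|$ is the Hilbert space or operator norm, and $\proj f$ is the operator $g\mapsto\ip fgf$. The space $H^\infty=\bigcap_kH^k$ carries its Fr\'echet topology. Functions inside operator expressions act by multiplication.

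\section{Local theory}

We begin with a local theory that covers all $V$ and $K$.

\begin{proposition}\label{lwp}
For each $u_0\in H^\infty$ there is a unique maximal solution $u\in C^1((T_-,T_+);H^\infty)$ of \eqref{eq}. If $T_+<\infty$, then $\|u(t)\|_{H^2}\to\infty$ as $t\nearrow T_+$, and likewise at $T_-$. If $u_{0,n}\to u_0$ in $H^\infty$ and $I\subset(T_-,T_+)$ is a compact interval, then $u_n$ is defined on $I$ for large $n$, and $u_n\to u$ in $C(I;H^\infty)$.
\end{proposition}

\begin{proof}
The map $u\mapsto\overline{u(-t,-x)}$ only replaces $V(x)$ by $V(-x)$, so we work forward in time. For $0\le\epsilon\le1$ consider
\begin{equation}\label{viscous}
u_t=(i+\epsilon)u_{xx}+2u\partial\Pi(|u|^2)-iWu .
\end{equation}
When $\epsilon>0$, this is locally solvable in each $H^k$, $k\ge2$, by contraction. Note that $\|W\|_{C^k}\lesssim_k1+M(u)$.

Let $u$ be a smooth solution of \eqref{viscous} with $\|u(t)\|_{H^2}\le\Lambda$, and suppose that
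\begin{equation}\label{linearized}
f_t=(i+\epsilon)f_{xx}+2u\partial\Pi(\overline uf+u\overline f)+r .
\end{equation}
Put $g=u\overline f$. Since $u\partial\Pi\overline u$ is antisymmetric,
\[
\tfrac d{dt}\|f\|^2\le4\Re\int g\,\partial\Pi g\,dx+2\|f\|\|r\| .
\]
We remove the first term by a normal form correction. We have $g_t=(\epsilon-i)g_{xx}+\tilde r$ with $\|\tilde r\|_{H^{-1}}\lesssim_\Lambda\|f\|+\|r\|$, because $L^1\subset H^{-1}$ and $H^1$ functions multiply $H^{-1}$. Define
\[
\mathcal E=\|f\|^2+\Re\int g\,\varphi(D)g\,dx,\qquad \varphi(\xi)=\frac{2i}{(\epsilon-i)\xi}\mathbf 1_{\xi>\kappa},
\]
with $\kappa=\kappa(\Lambda)\geq1$ so large that $\frac12\|f\|^2\le\mathcal E\le\frac32\|f\|^2$. For $\xi>\kappa$ we have $4i\xi-2(\epsilon-i)\xi^2\varphi(\xi)=0$. Hence only frequencies up to $\kappa$ remain in the first term, and
\begin{equation}\label{energy estimate}
\tfrac d{dt}\mathcal E\lesssim_\Lambda\|f\|^2+\|r\|^2 .
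\end{equation}

By the Leibniz rule and the Gagliardo--Nirenberg inequalities, $f=\partial^ku$ solves \eqref{linearized} with $\|r\|\lesssim_{k,\Lambda}\|u\|_{H^k}$. Using \eqref{energy estimate} first for $k\le2$ and then for all $k$, we bound every $H^k$ norm, uniformly in $\epsilon$, on an interval whose length depends only on an upper bound for $\|u_0\|_{H^2}$.

If $v$ solves \eqref{viscous} with parameter $\epsilon'$ and $\|v(t)\|_{H^2}\le\Lambda$, then $f=u-v$ solves \eqref{linearized} with
\[
r=(\epsilon-\epsilon')v_{xx}+2f\partial\Pi(|v|^2)-2u\partial\Pi(|f|^2)-i(W[u]u-W[v]v).
\]
Thus $\|r\|\lesssim_\Lambda|\epsilon-\epsilon'|+\|f\|$. By \eqref{energy estimate} and interpolation, the solutions converge in $C_tH^\infty$ as $\epsilon\to0$. Taking $\epsilon=\epsilon'=0$ gives uniqueness and continuous dependence on short intervals. The remaining assertions follow by iteration.
\end{proof}

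\section{Newton's equation}

In this section we prove the following representation.

\begin{theorem}[Newton's equation]\label{newton}
Let $u_0\in H^\infty$. The system
\begin{equation}\label{N}
\dot X=2L,\qquad\dot L=-W'(X),\qquad W=V+K*\mu_t,
\end{equation}
in which $\mu_t$ is the spectral measure of $X(t)$ associated with $u_0$, has a unique global solution with $X(0)=x$ and $L(0)=\cL_{u_0}$. For $t\in(T_-,T_+)$ there is a unitary $U(t)$ such that
\[
U(t)u_0=u(t),\qquad X(t)=U(t)^*xU(t),\qquad L(t)=U(t)^*\cL_{u(t)}U(t).
\]
In particular, $\mu_t=|u(t)|^2dx$ for these times.
\end{theorem}

We give \eqref{N} its precise meaning in a setting that leaves room for point masses. Let $\cH=L^2(\R)\oplus\C^N$ with $N\ge0$, and extend $x$ and $D$ by zero to $\C^N$. Let $\cH^k=H^k\oplus\C^N$, with norm $\|\cdot\|_k$, and set
\[
\cH^\infty=\bigcap_k\cH^k,\qquad\cD=\{f\in\cH^1:xf\in\cH\}.
\]
Let $\cA$ be the algebra of bounded operators $B$ for which $\theta\mapsto e^{i\theta D}Be^{-i\theta D}$ is smooth in norm. Let $|B|_k$ be the sum of the norms of the derivatives of orders $0,\dots,k$ at $\theta=0$. Such an operator is bounded on $\cH^k$ with norm $\lesssim_k|B|_k$. The algebra $\cA$ contains $\Pi$, multiplication by $H^\infty$ functions, and rank-one operators formed from vectors in $\cH^\infty$.

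\begin{definition}
A \emph{state} is a triple $S=(X,L,q)$ with
\[
X=x+aD+B,\qquad L=D+C,\qquad q\in\cH^\infty,
\]
where $a\in\R$ and $B,C\in\cA$ are self-adjoint, such that for all $f,g\in\cD$,
\begin{equation}\label{ccr}
\ip{Xf}{Lg}-\ip{Lf}{Xg}=i\ip fg-\tfrac i{2\pi}\ip fq\ip qg .
\end{equation}
Convergence and boundedness of states refer to $(a,B,C,q)\in\R\times\cA\times\cA\times\cH^\infty$. We write $S\cong\tilde S$ if a unitary map carries one triple to the other; the values of $N$ may differ.
\end{definition}

The operators $X$ and $L$ are self-adjoint. The intersection of their domains is $\cD$, which is a core for both, and the domain of $L^k$ is $\cH^k$. Since $[x,\Pi]$ has the constant kernel $\frac i{2\pi}$, each $v\in H^\infty$ defines a state $S_v=(x,\cL_v,v)$ with $N=0$.

For a general state we let $\mu$ be the spectral measure of $X$ associated with $q$. With $W=V+K*\mu$, \eqref{admissible} gives
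\begin{equation}\label{force}
W'(X)=\int is\,e^{isX}\big(d\alpha_V(s)+\ip q{e^{-isX}q}\,d\alpha_K(s)\big).
\end{equation}
By a solution of \eqref{N} we mean that $q$ is constant, $X(t)=x+(a+2t)D+B(t)$, and $L(t)=D+C(t)$, where $B$ and $C$ are norm-continuous and
\begin{equation}\label{integral}
B(t)=B(0)+2\int_0^tC(\tau)\,d\tau,\qquad C(t)=C(0)-\int_0^tW'(X(\tau))\,d\tau .
\end{equation}
The integrals are taken in the strong sense; note that $e^{isX(\tau)}$ is strongly continuous in $(s,\tau)$.

\begin{lemma}\label{exponentials}
Let $Y_0$ be $D$ or $x+aD$. Let $Y=Y_0+B$ and $\tilde Y=Y_0+\tilde B$, with $B,\tilde B\in\cA$ self-adjoint. Then $e^{isY}\in\cA$ and $\|e^{isY}-e^{is\tilde Y}\|\le|s|\|B-\tilde B\|$. For $k\ge1$,
\begin{align*}
|e^{isY}|_k&\le\langle s\rangle^kc_k(|B|_{k-1})\,(1+|B|_k),\\
|e^{isY}-e^{is\tilde Y}|_k&\le\langle s\rangle^{2k+1}c_k(|B|_k+|\tilde B|_k)\,|B-\tilde B|_k,
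\end{align*}
where the increasing functions $c_k$ do not depend on $a$.
\end{lemma}

\begin{proof}
The operator $Y_\theta=e^{i\theta D}Ye^{-i\theta D}$ is a bounded perturbation of $Y$ that is smooth in $\theta$. By Duhamel's formula, $\partial_\theta^ke^{isY_\theta}$ is a sum of time-ordered integrals of products of unitaries and operators $\partial_\theta^{j_1}Y_\theta,\dots,\partial_\theta^{j_l}Y_\theta$, where $j_1+\dots+j_l=k$. This gives the bound on $|e^{isY}|_k$. The bounds on the difference follow from
\[
e^{isY}-e^{is\tilde Y}=i\int_0^se^{i(s-\sigma)Y}(B-\tilde B)e^{i\sigma\tilde Y}\,d\sigma .\qedhere
\]
\end{proof}

\begin{proposition}\label{flow}
Each state $S$ is the initial value of a unique global solution $S(t)$ of \eqref{N}, and each $S(t)$ is a state. A unitary equivalence between two states also intertwines their trajectories.

For $S$ in a bounded set and $t$ in a bounded interval, the following hold in each norm $|\cdot|_k$. The operators $B(t)$, $C(t)$, and $W'(X(t))$ are bounded, and for fixed $a$ they are Lipschitz in $(B(0),C(0),q)$. The operators $B(t)$ and $C(t)$ are Lipschitz in $t$.
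\end{proposition}

\begin{proof}
By Lemma~\ref{exponentials}, the force \eqref{force} is bounded and globally Lipschitz in $B$ in operator norm. This gives existence and uniqueness for \eqref{integral}. Once $|B|_{k-1}$ is bounded, $|W'(X)|_k$ grows at most linearly in $|B|_k$. By induction on $k$, the Picard iterates are bounded in every $|\cdot|_k$ on bounded time intervals. The last estimate in Lemma~\ref{exponentials} then gives their convergence in $\cA$ and, with Gr\"onwall's inequality, the Lipschitz bounds.

For $f,g\in\cD$, the time derivative of the left side of \eqref{ccr} is
\[
2\ip{Lf}{Lg}-\ip{Xf}{W'(X)g}+\ip{W'(X)f}{Xg}-2\ip{Lf}{Lg}=0,
\]
so $S(t)$ is a state.

Finally, $L(t)$ is a bounded perturbation of $L(0)$, and $X(t)$ is a bounded perturbation of the closure of $X(0)+2tL(0)$ on the intersection of the two domains. The integral equations for these perturbations involve only the triple $S$. Uniqueness therefore gives the assertion about unitary equivalence.
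\end{proof}

\begin{proof}[Proof of Theorem~\ref{newton}]
Proposition~\ref{flow} gives the global solution. Equation \eqref{eq} reads $u_t=(\cP-iW)u$, where $\cP=i\partial^2+Q$ and $Q=2u\partial\Pi\overline u$. We claim that
\begin{equation}\label{lax}
\partial_t\cL_u=[\cP-iW,\cL_u]-W' .
\end{equation}
For $W=0$ this is the Lax equation of \cite{GL,KLV}. We verify it because we are not in the Hardy space. Put $A=u\Pi\overline u$ and $n=\partial\Pi(|u|^2)$. Then $(|u|^2)'=n+\overline n$, and $\Pi n\Pi=n\Pi$. Hence
\begin{align*}
[Q,A]&=2u\Pi(|u|^2)'\Pi\overline u=2u(n\Pi+\Pi\overline n)\overline u,\\
[Q,D]-[i\partial^2,A]&=-iu''\Pi\overline u+iu\Pi\overline u''.
\end{align*}
Since $u_t=iu''+2un-iWu$, it follows that $-\partial_tA=[\cP,\cL_u]+[iW,A]$. Together with $[-iW,D]=W'$, this proves \eqref{lax}.

The operators $\cP-iW$ are skew-adjoint on the fixed domain $H^2$ and strongly $C^1$ in $t$. They therefore generate a unitary propagator $U(t)$ preserving $H^2$ \cite[Theorem X.70]{RS}, and $U(t)u_0=u(t)$. Define $X(t)$ and $L(t)$ by the formulas in the theorem. The spectral measure of $X(t)$ associated with $u_0$ is $|u(t)|^2dx$. By \eqref{lax},
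\[
L(t)=\cL_{u_0}-\int_0^tW'(X(\tau))\,d\tau
\]
as forms on $H^2$, and hence as self-adjoint operators.

Next, $\frac d{dt}U^*e^{isx}U=U^*[e^{isx},\cP]U$ on $H^2$, and
\[
e^{-isx}\cP e^{isx}-\cP=-2isD-is^2+2iu\big((D+s)_+-D_+\big)\overline u .
\]
Thus $s^{-1}[e^{isx},\cP]\to2i\cL_u$ as $s\to0$, strongly and boundedly as operators from $H^1$ to $L^2$. Integrating in time and letting $s\to0$, we find that every Schwartz function $f$ is in the domain of $X(t)$, and
\[
X(t)f=xf+2\int_0^tL(\tau)f\,d\tau .
\]
The right side is a bounded symmetric perturbation of $x+2tD$, so it is essentially self-adjoint on Schwartz functions. Hence $(X,L)$ solves \eqref{integral}, and uniqueness completes the proof.
\end{proof}

\section{The structure of states}\label{s:structure}

Here we classify all states and deduce a blowup criterion. Let $x_1,\dots,x_N$ be distinct real numbers, let $p_1,\dots,p_N\in\R$, and let $w\in H^\infty$ vanish at each $x_j$. Write $e_j$ for the standard basis of $\C^N$, and set $v_j=w/(x-x_j)\in H^\infty$ and $\gamma=-i/\sqrt{2\pi}$. The corresponding \emph{model state} is
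\begin{equation}\label{model}
\begin{gathered}
X=x\oplus\operatorname{diag}(x_j),\qquad q=w+\sqrt{2\pi}\sum_je_j,\\
Lf=\cL_wf+\sum_j\ip{\gamma v_j}fe_j\quad(f\in H^1),\qquad
Le_k=\gamma v_k+p_ke_k-\sum_{j\ne k}\frac{i\,e_j}{x_j-x_k}.
\end{gathered}
\end{equation}
One checks \eqref{ccr} block by block. Its spectral measure is the right side of \eqref{limit}.

\begin{theorem}[Structure of states]\label{structure}
Every state is unitarily equivalent to a model state.
\end{theorem}

We call a state \emph{regular} if $X$ has no eigenvalue. By the theorem, this holds exactly when $S\cong S_v$ for some $v\in H^\infty$.

Fix a state with $q\ne0$. For $\Im z>0$ put
\[
R=(X-z)^{-1},\qquad m(z)=\ip q{Rq},\qquad\nu(z)=-\frac{2\pi}{m(z)},\qquad E=1+\|Lq\| .
\]
By Lemma~\ref{exponentials}, $R$ and $R^*$ map $\cH^1$ into $\cD$. Applying \eqref{ccr} to $R^*f$ and $Rq$, with $f\in\cH^1$, gives
\begin{equation}\label{LR}
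LRq=RLq+i\big(R-\tfrac m{2\pi}\big)Rq .
\end{equation}
Pairing with $q$ yields the Riccati equation
\begin{equation}\label{riccati}
m'=\tfrac1{2\pi}m^2-i\big(\ip{Lq}{Rq}-\ip{R^*q}{Lq}\big).
\end{equation}

\begin{lemma}\label{box}
Let $y\in\R$, $0<r\le(70E)^{-1}$, and $\Omega=\{|\Re z-y|\le r,\ 0<\Im z\le r\}$. If $|\nu(z_0)|\le r$ for some $z_0\in\Omega$, then
\begin{equation}\label{box estimate}
|\nu(z)-\nu(z_0)-(z-z_0)|\le70Er^2\qtq{for all}z\in\Omega .
\end{equation}
Consequently, for $0<\eta\le1$,
\begin{equation}\label{no concentration}
r|m(y+ir)|<\frac{2\pi}{1+\eta+70Er}\quad\Longrightarrow\quad\sup_{0<\epsilon\le r}|m(y+i\epsilon)|\le\frac{2\pi}{\eta r}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\|Rq\|^2=\|R^*q\|^2=\Im m/\Im z$, equation \eqref{riccati} implies
\[
|\nu'-1|\le E|\nu|^{3/2}(\Im z)^{-1/2}.
\]
Join $z_0$ to $z$ by going up to height $r$, across, and down. The integral of $(\Im z)^{-1/2}$ along this path is at most $6\sqrt r$. As long as $|\nu|\le5r$, the left side of \eqref{box estimate} is therefore at most $68Er^2$, which in turn gives $|\nu|<5r$. A continuity argument proves \eqref{box estimate}.

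If $|\nu(y+i\epsilon)|\le\eta r$ for some $\epsilon\le r$, then \eqref{box estimate} gives $|\nu(y+ir)|\le r(1+\eta+70Er)$. This proves \eqref{no concentration}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
If $q=0$, Steps 1 and 2 are vacuous.

\emph{Step 1: The spectral measure.} Suppose that $m$ is unbounded near $y\in\R$. Choose $z_n\to y$ with $\nu(z_n)\to0$, and apply \eqref{box estimate} with $z_0=z_n$ and $r=|z-y|$. In the limit, $\nu(z)=z-y+O(|z-y|^2)$, that is,
\[
m(z)=\frac{2\pi}{y-z}+O(1)\qtq{as}z\to y .
\]
Thus $\mu(\{y\})=2\pi$, and there are only finitely many such points $x_j$. For fixed $r$ we have $m(y+ir)\to0$ as $|y|\to\infty$, so \eqref{no concentration} bounds $m$ for large $|\Re z|$. Hence $m-\sum_j2\pi/(x_j-z)$ is bounded, and
\[
\mu=\rho\,dx+2\pi\sum_j\delta_{x_j}\qtq{with}\rho\in L^\infty .
\]
Define unit eigenvectors $\psi_j$ by $\sqrt{2\pi}\,\psi_j=\mathbf 1_{\{x_j\}}(X)q$.

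\emph{Step 2: $\psi_j\in\cH^1$.} Let $y=x_j$ and $z=y+i\epsilon$. Put
\[
q^\flat=q-\sqrt{2\pi}\,\psi_j,\qquad m^\flat=\ip{q^\flat}{Rq^\flat},\qquad J=\|Rq^\flat\|^2 .
\]
Then $m=2\pi/(y-z)+m^\flat$, and $m^\flat=O(1)$ as $\epsilon\to0$. Substituting in \eqref{riccati}, we get
\[
(y-z)(m^\flat)'=2m^\flat+c+O\big(\epsilon(1+\sqrt J)\big),
\]
where $c=2\sqrt{2\pi}\Im\ip{Lq}{\psi_j}$ is real. Now $\Im m^\flat=\epsilon J$ and $|(m^\flat)'|\le J$. Taking imaginary parts gives $2J\le J+O(1+\sqrt J)$, so $J$ is bounded.

Since $R-(y-z)^{-1}=(y-z)^{-1}(y-X)R$, equation \eqref{LR} shows that
\[
\epsilon\|LRq\|\le\|Lq\|+\|(X-y)R^2q^\flat\|+O(1)\le\sqrt J+O(1).
\]
As $-i\epsilon Rq\to\sqrt{2\pi}\,\psi_j$, we conclude that $\psi_j\in\cH^1$.

\emph{Step 3: The Weyl relation.} The group $e^{isX}$ preserves $\cD$. Differentiating $\ip{e^{-isX}f}{Le^{-isX}g}$ in $s$ and using \eqref{ccr}, we obtain
\begin{equation}\label{weyl}
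e^{isX}Le^{-isX}=L-s+\frac1{2\pi}\int_0^s\proj{e^{i\sigma X}q}\,d\sigma .
\end{equation}
Let $\cH_c$ be the orthogonal complement of the $\psi_j$, and let $q_c$ be the component of $q$ in $\cH_c$. By Step 2, the compression $L_c$ of $L$ to $\cH_c$ is self-adjoint. The spectral measure of $q_c$ is $\rho\,dx$, so by Plancherel's theorem the operator
\begin{equation}\label{A}
A=\frac1{2\pi}\int_0^\infty\proj{e^{i\sigma X}q_c}\,d\sigma
\end{equation}
is bounded by $\|\rho\|_{L^\infty}$. Compressing \eqref{weyl} gives
\[
e^{isX}(L_c+A)e^{-isX}=L_c+A-s .
\]
By the Stone--von Neumann theorem \cite{Fol}, we may identify $\cH_c$ with $L^2(\R;\C^d)$, where $0\le d\le\infty$, in such a way that $X=x$ and $L_c+A=D$.

\emph{Step 4: $d=1$.} In the original representation, $\cD$ embeds compactly in $\cH$. Hence $X+iL:\cD\to\cH$ is a compact perturbation of $x+(a+i)D$. On the $L^2$ component, a free Schr\"odinger evolution conjugates this operator to $x+\partial_x$, which is onto and has a one-dimensional kernel. So $X+iL$ is Fredholm of index one.

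In the new representation, compactness of the same embedding forces $d<\infty$, and the same computation gives index $d$. Thus $d=1$. Writing $w\in L^2\cap L^\infty$ for $q_c$, we have $A=w\Pi\overline w$ and $L_c=\cL_w$.

\emph{Step 5: The remaining entries.} Identify $\psi_k$ with $e_k$, and take $g=e_k$ in \eqref{ccr}:
\[
\ip{(X-x_k)f}{Le_k}=i\ip f{e_k}+\gamma\ip fq .
\]
Taking $f$ Schwartz, and then $f=e_j$, shows that $L$ has the form \eqref{model} with $v_k=w/(x-x_k)\in L^2$.

It remains to prove that $w\in H^\infty$; that $w(x_k)=0$ then follows from $v_k\in L^2$. Write $L^nq=f_n+\sum_kc_{n,k}e_k$. Then $f_n\in H^1$, $f_0=w$, and
\begin{equation}\label{recursion}
Df_n=f_{n+1}+w\Pi(\overline wf_n)-\gamma\sum_kc_{n,k}v_k .
\end{equation}
For $n=0$ this reads $w'+v_k=G_k$, where $G_k=i(f_1+w\Pi|w|^2)-\sum_{l\ne k}v_l$. Thus $((x-x_k)w)'=(x-x_k)G_k$, and so
\[
v_k(x)=\int_0^1\theta\,G_k\big(x_k+\theta(x-x_k)\big)\,d\theta .
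\]
Suppose that all $f_n\in H^{r+1}$ and all $v_k\in H^r$, as is true for $r=0$. Then $v_k$ is $H^{r+1}$ away from $x_k$, and $G_k$ is $H^{r+1}$ near $x_k$. The last formula gives $v_k\in H^{r+1}$, and \eqref{recursion} gives $f_n\in H^{r+2}$. Induction completes the proof.
\end{proof}

We also need to pass from convergence of states to convergence of functions.

\begin{lemma}\label{continuity}
Suppose that $S_n\to S$ and $S\cong S_v$. Then $S_n$ is regular for large $n$. If $S_n\cong S_{v_n}$, then $e^{i\theta_n}v_n\to v$ in $H^\infty$ for suitable $\theta_n\in\R$.
\end{lemma}

\begin{proof}
We have $e^{isX_n}\to e^{isX}$ strongly. Since $m(z)=i\int_0^\infty e^{isz}\ip q{e^{-isX}q}\,ds$, it follows that $m_n(y+ir)\to m(y+ir)$ uniformly in $y$ for each $r>0$. As $v$ is bounded, we may fix $r\le(70\sup_nE_n)^{-1}$ with $\sup_yr|m(y+ir)|\le1$. By \eqref{no concentration} with $\eta=1$, for large $n$ we have $|m_n|\le2\pi/r$ on $0<\Im z\le r$. So $\mu_n$ has density at most $2/r$. By Theorem~\ref{structure}, $S_n$ is regular and $\|v_n\|_{L^\infty}^2\le2/r$.

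For each $j$, the functions $f_j=\cL_{v_n}^jv_n$ are bounded in $L^2$, and $Df_j=f_{j+1}+v_n\Pi(\overline{v_n}f_j)$. By induction on $k$, each $f_j$ is bounded in $H^k$. In particular, $v_n$ is bounded in $H^\infty$.

Let $\Phi_n$ carry $S_n$ to $S_{v_n}$. Then $\Phi_n^*D\Phi_n=L_n+A_n$, where the operators $A_n$ are given by \eqref{A} and are uniformly bounded. The part of \eqref{A} over $0<\sigma<s$ converges as $n\to\infty$. The rest, applied to $f\in\cH^1$, has norm
\[
\big\|v_n\mathbf 1_{D>s}(\overline{v_n}\,\Phi_nf)\big\|\lesssim s^{-1}\|\Phi_nf\|_{H^1}\lesssim s^{-1}\|f\|_1 .
\]
Hence $A_n\to A$ strongly, and so $e^{ib(L_n+A_n)}\to e^{ib(L+A)}$ strongly. This shows that
\[
\ip{v_n}{e^{isx}e^{ibD}v_n}\to\ip v{e^{isx}e^{ibD}v}\qtq{for all}(s,b)\in\R^2 .
\]
Moyal's identity \cite{Fol} states that the $L^2(\R^2)$ inner product of two such functions, formed from $f$ and $g$, equals $2\pi|\ip fg|^2$. The convergence therefore also holds weakly in $L^2(\R^2)$, and $|\ip{v_n}v|\to\|v\|^2$. Since $\|v_n\|\to\|v\|$, we obtain $e^{i\theta_n}v_n\to v$ in $L^2$. Interpolation finishes the proof.
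\end{proof}

\begin{corollary}[Blowup criterion]\label{criterion}
The lifespan $(T_-,T_+)$ is the largest interval containing $0$ on which the trajectory $S(t)$ of $S_{u_0}$ is regular.
\end{corollary}

\begin{proof}
By Theorem~\ref{newton}, $S(t)\cong S_{u(t)}$ on $(T_-,T_+)$. If $T_+<\infty$ and $S(T_+)$ were regular, Lemma~\ref{continuity} would bound $\|u(t)\|_{H^2}$ as $t\nearrow T_+$, contrary to Proposition~\ref{lwp}. The same argument applies at $T_-$.
\end{proof}

\section{Instability of point masses}\label{s:perturb}

The aim of this section is the following.

\begin{theorem}[Instability of point masses]\label{instability}
Let $S_0=(X_0,L_0,q_0)$ be a model state with $N\ge1$.
\begin{enumerate}
\item[(a)] If $w'(x_j)\ne0$ for all $j$, then $S_0(t)$ is regular for all small $t\ne0$.
\item[(b)] In all cases, there are $\delta>0$ and states $S^n\to S_0$ such that $S^n(t)$ is regular for all $n$ and all $|t|\le\delta$.
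\end{enumerate}
\end{theorem}

In (b), it is essential that $\delta$ does not depend on $n$. We compare eigenvectors by means of a Hardy-type inequality.

\begin{lemma}\label{hardy}
Let $(X,L,q)$ range over a bounded set of states, and let $y\in\R$. If $f\in\cD\cap\cH^\infty$ and $G=(X-y)f\in\cH^\infty$, then
\[
\|f\|_k\lesssim_k|\ip qf|+\|G\|_{k+1},
\]
uniformly in $y$ and in the state.
\end{lemma}

\begin{proof}
Since $\cD$ is a core for $X$, \eqref{ccr} and induction show that $L^nf\in\cD$ and
\[
(X-y)L^nf=L^nG+inL^{n-1}f-\tfrac i{2\pi}\sum_{j+l=n-1}\ip{L^jq}fL^lq .
\]
Take $n=2k+1$ and pair with $f$. This gives
\[
(2k+1)\|L^kf\|^2\le2\|L^{k+1}G\|\|L^kf\|+\tfrac1{2\pi}\sum_{j+l=2k}|\ip{L^jq}f||\ip{L^lq}f| .
\]
For $k=0$ we obtain $\|f\|\lesssim|\ip qf|+\|LG\|$. For $k\ge1$ the sum is $O(\|f\|^2)$, and the lemma follows.
\end{proof}

We now construct a family of states through $S_0$. Choose $\chi_j\in C_c^\infty(\R)$ equal to $(x-x_j)+(x-x_j)^2$ near $x_j$ and zero near the other $x_k$. For $\zeta\in\C^N$ with $|\zeta|:=\sum_j|\zeta_j|\le1$, let $(X_0,L_\zeta,q_\zeta)$ be the model state in which $w$ is replaced by $w_\zeta=w+\sum_j\zeta_j\chi_j$.

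Let $\ell_j(f)$ be the value at $x_j$ of the $L^2$ component of $f\in\cH^1$. This functional is bounded on $\cH^1$, and
\begin{equation}\label{ell}
\ell_j(e_k)=0,\qquad\ell_j\big((X_0-y)f\big)=(x_j-y)\ell_j(f)
\end{equation}
whenever $f$ and $X_0f$ belong to $\cH^1$. Since $w_\zeta(x_j)=0$, \eqref{model} gives
\begin{equation}\label{golden}
\ell_j(L_\zeta e_j)=\gamma w_\zeta'(x_j),\qquad\ell_j(L_\zeta^2e_j)=\gamma\big(p_jw_\zeta'(x_j)-\tfrac i2w_\zeta''(x_j)\big).
\end{equation}
Both are affine in $\zeta_j$, with slopes $\gamma$ and $\gamma(p_j-i)$. These slopes are linearly independent over $\R$.

We replace $L_\zeta^2$ by a bounded operator. For $0<b\le1$, let $g(\lambda)=2b^{-2}(1-\cos b\lambda)$. Then $g(L_\zeta)\in\cA$, and on $\cH^\infty$,
\[
g(L_\zeta)-L_\zeta^2=\int_{-b}^b\frac{b-|s|}{b^2}\int_0^siL_\zeta^3e^{is'L_\zeta}\,ds'\,ds .
\]
By Lemma~\ref{exponentials}, the map $\zeta\mapsto L_\zeta^3e^{isL_\zeta}e_j\in\cH^1$ is Lipschitz, uniformly for $|s|\le1$. For real $t$ and $\sigma$, put $\Theta_\zeta=\sigma g(L_\zeta)+2tL_\zeta$. Then \eqref{golden} gives constants $c_0,C_0>0$, independent of $b$, such that
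\begin{equation}\label{transversal}
\big|\ell_j\big((\Theta_{\tilde\zeta}-\Theta_\zeta)e_j\big)\big|\ge c_0(|t|+|\sigma|)|\tilde\zeta_j-\zeta_j|-C_0b|\sigma||\tilde\zeta-\zeta| .
\end{equation}
Fix $b$ so that $C_0b\le c_0/4$.

Because $g(L_\zeta)$ commutes with $L_\zeta$, the triple
\[
S_{\sigma,\zeta}=\big(X_0+\sigma g(L_\zeta),\,L_\zeta,\,q_\zeta\big)
\]
is a state. Let $X_\zeta(t)$ be the first component of its trajectory, where $\sigma$ is suppressed. We take $|t|,|\sigma|\le\delta\le1$ and write $r=|t|+|\sigma|$. Implicit constants below are independent of $t,\sigma,\zeta$, and $\delta$. By \eqref{integral} and Proposition~\ref{flow},
\begin{equation}\label{expansion}
X_\zeta(t)=X_0+\Theta_\zeta+\Xi_\zeta,\qquad|\Xi_\zeta|_k\lesssim t^2,\qquad|\Xi_{\tilde\zeta}-\Xi_\zeta|_k\lesssim t^2|\tilde\zeta-\zeta| .
\end{equation}
As operators from $\cH^{k+1}$ to $\cH^k$, we thus have
\begin{equation}\label{differences}
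X_\zeta(t)-X_0=O(r),\qquad X_{\tilde\zeta}(\tilde t)-X_\zeta(t)=O\big(|\tilde t-t|+r|\tilde\zeta-\zeta|\big).
\end{equation}

By Theorem~\ref{structure}, every eigenvalue $y$ of $X_\zeta(t)$ has an eigenvector $\psi\in\cD\cap\cH^\infty$ with
\begin{equation}\label{normalization}
\|\psi\|=1\qtq{and}\ip{q_\zeta}\psi=\sqrt{2\pi}.
\end{equation}

\begin{lemma}\label{localization}
If $\delta$ is small, then for each such pair $(y,\psi)$ there is an index $j$ with
\[
|y-x_j|+\|\psi-e_j\|_2\lesssim r .
\]
\end{lemma}

We say that the eigenvalue has \emph{type} $j$.

\begin{proof}
Lemma~\ref{hardy} gives $\|\psi\|_k\lesssim_k1$. By \eqref{differences}, $\|(X_0-y)\psi\|_3\lesssim r$. Write $\psi=f+\sum_lc_le_l$ and $G=(x-y)f$. Since $f(x)=\int_0^1G'(y+\theta(x-y))\,d\theta$, we have $\|f\|_{H^2}\lesssim\|G\|_{H^3}\lesssim r$. Also $|x_l-y||c_l|\lesssim r$ for each $l$.

For small $\delta$, some $j$ has $|c_j|\gtrsim1$. Then $|y-x_j|\lesssim r$, and so $|c_l|\lesssim r$ for $l\ne j$. Finally, \eqref{normalization} gives $c_j=1+O(r)$.
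\end{proof}

\begin{proof}[Proof of Theorem~\ref{instability}]
(a) Take $\sigma=0$ and $\zeta=0$, and suppose that $X=X_\zeta(t)$ has an eigenvalue $y$ of type $j$. Apply $\ell_j$ to the equation $(X-X_0)\psi+(X_0-y)\psi=0$. By \eqref{ell}, \eqref{golden}, \eqref{expansion}, and Lemma~\ref{localization},
\[
0=2t\gamma w'(x_j)+O(t^2).
\]
This is impossible for small $t\ne0$.

(b) Fix $0<|\sigma|\le\delta$. Let $\Gamma_j$ be the set of $(t,\zeta)$, with $|t|\le\delta$ and $|\zeta|\le1$, for which $X_\zeta(t)$ has an eigenvalue of type $j$. Take two points $(t,\zeta)$ and $(\tilde t,\tilde\zeta)$ of $\Gamma_j$ with $|\tilde t|\le|t|$, and corresponding normalized pairs $(y,\psi)$ and $(\tilde y,\tilde\psi)$. Put
\[
X=X_\zeta(t),\quad\Delta=X_{\tilde\zeta}(\tilde t)-X,\quad f=\tilde\psi-\psi,\quad d=|\tilde t-t|+r|\tilde\zeta-\zeta| .
\]
Then
\begin{equation}\label{difference equation}
(X-y)f=(\tilde y-y)\tilde\psi-\Delta\tilde\psi .
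\end{equation}
Pairing with $\psi$, and using \eqref{differences} and $\ip\psi{\tilde\psi}=1+O(r)$, we find that $|\tilde y-y|\lesssim d$. Hence $\|(X-y)f\|_3\lesssim d$. Since $q_\zeta-q_{\tilde\zeta}$ is orthogonal to $e_j$, \eqref{normalization} gives
\[
|\ip{q_\zeta}f|=|\ip{q_\zeta-q_{\tilde\zeta}}{\tilde\psi-e_j}|\lesssim r|\tilde\zeta-\zeta|\le d .
\]
By Lemma~\ref{hardy}, $\|f\|_2\lesssim d$.

Now apply $\ell_j$ to \eqref{difference equation}. In view of \eqref{ell},
\[
\ell_j(\Delta e_j)=(\tilde y-y)\ell_j(\tilde\psi-e_j)-\ell_j\big(\Delta(\tilde\psi-e_j)\big)-\ell_j\big((X-X_0)f\big)-(x_j-y)\ell_j(f).
\]
Each of the four terms on the right is $O(rd)$. On the other hand, \eqref{expansion} and \eqref{differences} give
\[
\ell_j(\Delta e_j)=\ell_j\big((\Theta_{\tilde\zeta}-\Theta_\zeta)e_j\big)+O\big(|\tilde t-t|+t^2|\tilde\zeta-\zeta|\big).
\]
Combining these with \eqref{transversal}, we obtain
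\[
c_0r|\tilde\zeta_j-\zeta_j|\le C|\tilde t-t|+\big(Cr+\tfrac14c_0\big)r|\tilde\zeta-\zeta| .
\]
Choose $\delta$ so that $2C\delta\le c_0/4$. Since $|\sigma|\le r\le2\delta$, it follows that
\[
|\tilde\zeta_j-\zeta_j|\le\frac{2C}{c_0|\sigma|}|\tilde t-t|+\sum_{k\ne j}|\tilde\zeta_k-\zeta_k| .
\]

Thus on $\Gamma_j$, the coordinate $\zeta_j$ is a Lipschitz function of the $2N-1$ real variables $t$ and $(\zeta_k)_{k\ne j}$. The projection of $\Gamma_j$ to $\C^N$ is therefore a null set. For almost every $\zeta$, the state $S_{\sigma,\zeta}(t)$ is regular for all $|t|\le\delta$. As $\delta$ does not depend on $\sigma$, we may choose nonzero $\sigma_n\to0$ and such parameters $\zeta^n\to0$, and set $S^n=S_{\sigma_n,\zeta^n}$.
\end{proof}

\section{The threshold and generic global existence}

We can now prove the results for \eqref{eq}. Along a trajectory, the characteristic function $\ip q{e^{isX(t)}q}$ is continuous in $t$, so $\mu_t$ is weakly continuous.

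\begin{proof}[Proof of Theorem~\ref{profiles}]
Suppose that $T_+<\infty$. By Corollary~\ref{criterion} and Theorem~\ref{structure}, $S(T_+)$ is equivalent to a model state $S_0$ with $N\ge1$. Weak continuity of $\mu_t$ gives \eqref{limit}.

If $w=0$, then the unitary $(-1)\oplus1$ on $L^2\oplus\C^N$ fixes $S_0$. By Proposition~\ref{flow}, it fixes $S_0(t)$ for all $t$. Then $\C^N$ reduces the position operator at every time, so that no state on the trajectory is regular. This is false for times just before $T_+$, and hence $w\ne0$.

For the converse, form the model state $S_0$ from the given $x_j$ and $w$, with any $p_j$. By Theorem~\ref{instability}(a), there is $\delta>0$ such that $S_0(t)$ is regular for $-\delta\le t<0$. Choose $u_0\in H^\infty$ with $S_{u_0}\cong S_0(-\delta)$. By Corollary~\ref{criterion}, $T_+=\delta$, and \eqref{limit} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
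(a) By Theorem~\ref{profiles} and time reversal, a solution that is not global has mass $2\pi N+\|w\|^2>2\pi$.

Equation \eqref{eq} gives $\partial_t|u|^2=-2\partial_x\Re(\overline u\,\cL_uu)$, and Theorem~\ref{newton} gives
\[
\tfrac d{dt}\|\cL_uu\|^2=-2\int W'\Re(\overline u\,\cL_uu)\,dx .
\]
Since $K$ is even, the energy
\[
\|\cL_uu\|^2+\int V|u|^2+\tfrac12\int(K*|u|^2)|u|^2
\]
is conserved. Hence $\|\cL_uu\|$ is bounded in time. We always have $r|m(y+ir)|\le M(u)$. If $M(u)<2\pi$, the hypothesis of \eqref{no concentration} therefore holds for all $y$ and $t$, once $\eta$ and $r$ are fixed small enough. This bounds $\|u(t)\|_{L^\infty}$, and then $Du=\cL_uu+u\Pi(|u|^2)$ bounds $\|u(t)\|_{H^1}$.

(b) Apply Theorem~\ref{profiles} with $N=1$ and $\|w\|^2=M-2\pi$. If $u(t_n)$ were bounded in some $H^s$, $s>0$, along a sequence $t_n\nearrow T_+$, then $|u(t_n)|^2$ would be bounded in $L^p$ for some $p>1$. Its weak limit could not have an atom.

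(c) By Proposition~\ref{lwp}, the function $T_+:H^\infty\to(0,\infty]$ is lower semicontinuous. Hence $\{T_+=\infty\}=\bigcap_n\{T_+>n\}$ is a $G_\delta$ set. Moreover, by Baire's theorem, a lower semicontinuous function on a complete metric space is continuous at a dense set of points. It suffices to show that $T_+$ is discontinuous at every $u_0$ with $T:=T_+(u_0)<\infty$.

Let $S_0\cong S(T)$ be a model state. Take $S^n$ and $\delta$ from Theorem~\ref{instability}(b), decreasing $\delta$ so that $\delta<T$. By Proposition~\ref{flow},
\[
S^n(-\delta)\to S_0(-\delta)\cong S_{u(T-\delta)} .
\]
Lemma~\ref{continuity} provides $v_n\to u(T-\delta)$ in $H^\infty$ with $S_{v_n}\cong S^n(-\delta)$. By Corollary~\ref{criterion}, $T_+(v_n)>2\delta$. Solve \eqref{eq} backwards from $v_n$ for time $T-\delta$. By Proposition~\ref{lwp}, this is possible for large $n$, and it produces data $u_{0,n}\to u_0$ with $T_+(u_{0,n})>T+\delta$.

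Thus $\{T_+=\infty\}$ is a dense $G_\delta$ set. By time reversal, so is $\{T_-=-\infty\}$, and hence so is their intersection.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rough}]
By \cite[Theorem 1.1]{CFL}, \eqref{inls} is locally well-posed in $H^s$ for every $s>0$. The time of existence depends only on the norm, the solution map is locally Lipschitz, and the solutions are the limits of $H^\infty$ solutions. Hence the data whose lifespan contains $[-n,n]$ form an open subset of $H^s$. These sets are dense by Theorem~\ref{main}(c).
\end{proof}

The construction also continues the density past blowup in a canonical way. If $u_{0,n}\to u_0$ in $H^\infty$ and the solutions $u_n$ are global, then Proposition~\ref{flow} gives $|u_n(t)|^2dx\rightharpoonup\mu_t$ for every $t\in\R$. Such approximations always exist, and the limit does not depend on them.

\section{Growth of Sobolev norms at finite depth}\label{s:growth}

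It remains to prove Theorem~\ref{exponential}. We use Hirota's bilinear method, which was applied to \eqref{inls} by Matsuno \cite{Mat}. Our solution should be viewed as a two-soliton in which one soliton has the limiting mass $2\pi$. On its own, that soliton would have zero width; the tail of the other keeps its width positive.

\begin{proof}[Proof of Theorem~\ref{exponential}]
The scaling $u\mapsto\ell^{1/2}u(\ell^2t,\ell x)$ preserves mass and replaces $h$ by $h/\ell$. Since $a$ is arbitrary, we may assume that $h=\pi/2$. Write $M=2\pi(1+\beta)$ with $0<\beta<1$, and set
\begin{gather*}
\lambda=\beta+\frac{ia}{4\beta},\qquad\eta=\frac{\lambda-1}{\lambda+1},\qquad\kappa=|\eta|^2\in(0,1),\qquad\omega=e^{i\pi\beta},\\
\phi=e^{\lambda x+i\lambda^2t},\qquad Y=e^{2x},\qquad Z=|\phi|^2=e^{2\beta x-at}.
\end{gather*}
The solution is $u=G/F$, where
\[
G=\sqrt{4\beta\sin\pi\beta}\;\phi\,(\eta Y-1),\qquad F=(\kappa Y-1)Z+\omega(Y-1).
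\]
Since $\omega$ is not real,
\begin{equation}\label{F size}
|F|\sim|\kappa Y-1|Z+|Y-1|>0\qtq{for}(t,x)\in\R^2 .
\end{equation}

\emph{Step 1: A linear equation for $u$.} We have
\[
iu_t+u_{xx}+2(\log F)_{xx}u=F^{-2}\mathcal B(G,F),
\]
where $\mathcal B(G,F)=i(G_tF-GF_t)+G_{xx}F-2G_xF_x+GF_{xx}$. Direct calculation gives
\begin{align*}
\mathcal B(\phi Y^j,Y^k)&=\big[(\lambda+2j-2k)^2-\lambda^2\big]\phi Y^{j+k},\\
\mathcal B(\phi Y^j,Y^kZ)&=\big[(\overline\lambda-2j+2k)^2-\overline\lambda{}^2\big]\phi Y^{j+k}Z .
\end{align*}
Therefore $\mathcal B(G,F)$ is a constant multiple of
\[
\omega\big[\eta(\lambda+1)-(\lambda-1)\big]\phi Y+\eta\big[\overline\eta(\overline\lambda+1)-(\overline\lambda-1)\big]\phi YZ=0 .
\]

\emph{Step 2: The density.} Using $1-\kappa=\beta|1-\eta|^2$, we compute
\[
-2\Im(F_x\overline F)=4\sin(\pi\beta)\,Z\big[(1-\kappa)Y+\beta(\kappa Y-1)(Y-1)\big]=|G|^2 .
\]
Thus $|u|^2=-2\partial_x\arg F$. The imaginary part of $F$ has the sign of $x$, and $F(t,0)<0$. Also $F\to-\omega$ as $x\to-\infty$, and $F/(\kappa YZ)\to1$ as $x\to+\infty$. Hence $\arg F$ decreases from $\pi(1+\beta)$ to $0$, and $M(u)=2\pi(1+\beta)$.

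\emph{Step 3: The nonlinearity.} The function $F$ is entire in $x$, and $F(x+i\pi)=\omega^2\overline{F(x)}$ for real $x$. Consider the boundary of a long rectangle $[-R,R]\times[0,\pi]$. Up to $o(1)$, the argument of $F$ changes by $-\pi(1+\beta)$ along each horizontal side, by $2\pi(1+\beta)$ along the right side, and by $0$ along the left side. So $F$ has no zeros in the strip $0\le\Im x\le\pi$.

It follows that $f=(\log F)_{xx}$ is holomorphic and exponentially decaying in this strip, with $f(x+i\pi)=\overline{f(x)}$. By Step 2,
\[
\partial_x|u|^2=i\big(f(x)-f(x+i\pi)\big).
\]
Taking Fourier transforms, we find that
\[
2\widehat f=\frac{2\xi}{1-e^{-\pi\xi}}\widehat{|u|^2}=\xi\big(1+\coth\tfrac{\pi\xi}2\big)\widehat{|u|^2}.
\]
That is, $2f=-i(1+i\mathcal T_h)\partial_x(|u|^2)$. By Step 1, $u$ solves \eqref{inls}.

\emph{Step 4: Growth.} Let $t\ge0$, $b=e^{-at}$, and $x_*=-\frac12\log\kappa>0$. On $|x|\le x_*/2$ we have $|F|\sim b+|x|$ by \eqref{F size}, and $|G|\sim b^{1/2}$ because $\eta$ is not real. There we also have $|\partial^jF|\lesssim1$ and $|\partial^jG|\lesssim b^{1/2}$. Hence
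\[
|u|\sim\frac{b^{1/2}}{b+|x|},\qquad|\partial^ju|\lesssim_j\frac{b^{1/2}}{(b+|x|)^{j+1}}\qquad(|x|\le x_*/2).
\]
For all other $x$, \eqref{F size} gives $|F|\sim(1+Y)(1+Z)$, and so $|\partial^ju|\lesssim_jZ^{1/2}/(1+Z)$. Thus $u(t)$ is Schwartz and $\|u(t)\|_{H^j}\lesssim_jb^{-j}$. Interpolation gives the upper bound for all $s\ge0$.

For the lower bound, note that $u(t)$ has mass $\gtrsim1$ in the interval $|x|\le bx_*/2$. By Bernstein's inequality, the frequencies $|\xi|\le c/b$ contribute only $O(c)$ mass to that interval. Choosing $c$ small, we see that the frequencies $|\xi|>c/b$ carry mass $\gtrsim1$. Therefore $\|u(t)\|_{H^s}\gtrsim_sb^{-s}$.

For $t\le0$, the same argument applies to $F/Z$ and $G/Z$, with $b=e^{at}$ and with the points $0$ and $x_*$ interchanged.
\end{proof}

\end{document}
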